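# Smoothly branched covers of spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed stably parallelizable manifold of dimension $n\ge5$ is a simple branched cover of $S^n$ whose branching set is a smoothly embedded orientable submanifold. We also characterize stably parallelizable manifolds as branched covers. For almost parallelizable manifolds, we show that the signature is the only obstruction to covering the sphere with a nonsingular branching set. The main step resolves the crossing singularities of a branching set without changing the covering manifold.

## 1. Introduction

Alexander showed in 1920 that a closed oriented PL $n$-manifold covers $S^n$ with branching along a subcomplex of codimension two [1]. One would like to know when this subcomplex can be chosen to be a submanifold. In dimension three it always can [7, 9, 15]. In dimension four, Piergallini reduced the singularities to transverse double points [18], and Iori and Piergallini removed those [10].

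In high dimensions the general results are negative. Berstein and Edmonds found manifolds, starting in dimension eight, which do not cover the sphere with a locally flat branching set [2], and Brand gave further restrictions [3]. These obstructions come from characteristic classes, which raises the following question.

> Is every closed parallelizable $n$-manifold a cover of $S^n$ branched along a smooth submanifold?

We recall this question as Gromov's [6]; the attribution is from memory. The positive results known to us in high dimensions concern special families, such as cyclic covers of knots and products with spheres. We answer the question affirmatively for all stably parallelizable manifolds.

Our approach has a parallel in Kjuchukova's work on dihedral covers of four-manifolds [12]. There, a singular point of the branching set is the cone on a knot whose cover is $S^3$. The cone is cut out and replaced by another cover with the same boundary, and the signature of the replacement contributes a defect. We apply a similar operation to the cone on a Hopf link, and arrange that the replacement has the same total space as the piece removed. It can then be inserted along a whole submanifold of singular points, in any dimension.

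We first fix the type of cover considered. All manifolds are smooth, and $D\subset\mathbb C$ is the closed unit disk. For a plane bundle $\xi$ with structure group $O(2)$, let $\xi^k$ be the bundle obtained by raising rotations to the $k$-th power. The formula $z\mapsto z^k$ defines a map of disk bundles $D(\xi)\to D(\xi^k)$.

**Definition 1.1.** A smooth map $f:X\to Y$ of oriented $n$-manifolds is a *branched immersion* if there is a compact codimension-two submanifold $R\subset X$ such that:

1. $f$ is an orientation-preserving immersion on $X-R$;
2. each component of $R$ has a tubular neighborhood $D(\xi)$ on which $f$ is the $k$-th power map, for some $k\ge2$, followed by an immersion $D(\xi^k)\to Y$.

We call $R$ the *ramification set*, $B=f(R)$ the *branching set*, and $k$ the *index* of the component. We call $f$ *framed* if the bundles $\xi$ are trivial.

A branched immersion of a closed manifold in $S^n$ is a branched cover in the usual sense. Its branching set may cross itself.

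**Definition 1.2.** A branched immersion $f:M\to S^n$ of a closed manifold is a *smooth cover* if $B$ is an embedded submanifold. A smooth cover is *simple* if all indices equal $2$ and $f$ is injective on $R$.

Our first theorem collects restrictions on smooth covers. It is a direct computation with the description of the tangent bundle used by Brand [3], and we do not claim it as new. We write $\sigma$ for the signature, which is zero unless $4$ divides $n$.

**Theorem 1.3 (Necessary condition).** *Let $f:M\to S^n$ be a smooth cover with $n\ge5$.*

1. *In rational cohomology, $p_1(M)^2=0$ and $p_j(M)=0$ for $j\ge2$. In particular, $\sigma(M)=0$.*
2. *If $B$ is orientable, then $p_1(M)$ also vanishes rationally.*
3. *If $f$ is framed and all indices are odd, then $M$ is stably parallelizable.*

The main result is a converse to the last statement.

**Theorem 1.4 (Sufficient condition).** *Let $M$ be a closed connected oriented stably parallelizable manifold of dimension $n\ge5$, and let $k\ge2$. There is a framed smooth cover $f:M\to S^n$ which is injective on its ramification set and has all indices equal to $k$. In particular, $M$ is a simple cover of $S^n$ branched along an embedded orientable submanifold.*

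**Corollary 1.5.** *In dimensions $n\ge5$, every homotopy sphere and every compact connected Lie group is a simple smooth cover of $S^n$. So is some finite cover of each closed hyperbolic manifold.*

For several classes of manifolds, the two theorems give a complete answer.

**Theorem 1.6.** *Let $M$ be a closed connected oriented manifold of dimension $n\ge5$.*

1. *$M$ is stably parallelizable if and only if it is a framed smooth cover of $S^n$ with all indices equal to $3$.*
2. *If the complement of a point in $M$ is parallelizable, then $M$ is a smooth cover of $S^n$ if and only if $\sigma(M)=0$.*
3. *If $\widetilde{KO}(M)$ is torsion-free, then $M$ is a smooth cover of $S^n$ with orientable branching set if and only if it is stably parallelizable.*

We do not classify all smooth covers of spheres (see Remark 2.1), and we obtain no bound on the degree.

The closest earlier work is the removal of double points in dimension four by Iori and Piergallini [10], who use an additional sheet. We also use the correspondence, going back to Montesinos [16], between modifications of a branching surface and handles of the cover. The first stage of our construction is in the spirit of the wrinkled maps of Eliashberg and Mishachev [4]. The new ingredients are Proposition 3.2, which separates two crossing branching sets while preserving both covers, and the induction on the index which allows it to be used repeatedly.

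Section 2 proves Theorem 1.3. Section 3 resolves a crossing in dimension four. Section 4 constructs the covers and proves the remaining results. Appendix A contains a lemma on permutations.

## 2. Signatures of smooth covers

We compare $TM$ with $f^*TS^n$. Their difference is concentrated along the ramification set, and embeddedness of the branching set forces most of it to vanish rationally.

*Proof of Theorem 1.3.* The differential of $f$ identifies $TM$ with $f^*TS^n$ away from $R$. Since $TS^n$ is stably trivial, the stable class of $TM$ is a sum of relative classes, one for each component $C$ of $R$.

Choose a connection on the normal bundle $\xi$ of $C$. On $D(\xi)$, the differential becomes a map $TC\oplus\xi\to TC\oplus\xi^k$. It is the identity on the first summand and multiplication by $kz^{k-1}$ on the second. Thus the relative class is pulled back from the Thom space of the universal plane bundle, and it restricts to $\xi-\xi^k$ on the zero section.

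If $\xi$ is trivial, this class is pulled back from $(D,\partial D)$, where its clutching function is $z^{k-1}$. For odd $k$, this function is trivial in $\pi_1(SO)=\mathbb Z/2\mathbb Z$. This proves (3).

Let $e_C$ be the rational Euler class of $\xi$, with coefficients twisted by $w_1(\xi)$, and let $i_!$ be the Gysin map of $C\subset M$. The reduced rational cohomology of the universal Thom space injects into that of its zero section. Hence the $j$-th power sum of the Pontryagin roots of $M$ is
$$
s_j(M)=\sum_C\,(1-k_C^{2j})\; i_!\big(e_C^{\,2j-1}\big). \tag{2.1}
$$

Let $\iota:B\to S^n$ be the inclusion and $e$ the twisted Euler class of its normal bundle. Since $H^4(S^n;\mathbb Q)=0$, we have
$$
e^2=\iota^*\iota_!(e)=0 .
$$
The normal bundle of $B$ pulls back to $\xi^k$ on $C$, so $e$ pulls back to $k_Ce_C$. Therefore $e_C^2=0$. Equation (2.1) gives $s_j=0$ for $j\ge2$, and
$$
s_1^2=\sum_C(1-k_C^2)^2\,i_!(e_C^3)=0.
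$$
Statement (1) follows from Newton's identities and the signature theorem.

If $B$ is orientable, then $e=\iota^*\iota_!(1)=0$. Hence $p_1=s_1=0$, which proves (2). $\square$

**Remark 2.1.** Smooth covers need not be stably parallelizable. Complex conjugation gives a double cover $\mathbb{CP}^2\to S^4$ branched along $\mathbb{RP}^2$ [13]. Move this surface into an open hemisphere. The quotient of $S^4\times S^m$ by the product of the two equatorial reflections is $S^{4+m}$. The composite
$$
\mathbb{CP}^2\times S^m\to S^4\times S^m\to S^{4+m}
$$
is a smooth cover whose total space has $p_1\neq0$. So orientability is needed in Theorem 1.3(2).

## 3. Resolving a crossing

Fix $k\ge2$ and put $K=2k-1$. We resolve a crossing of two branching disks of index $K$. First we split each disk into two disks of index $k$. Then we remove the four resulting intersection points by attaching tubes. A tube changes the cover by surgery, so each tube is accompanied by a small branching sphere which cancels this change.

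Let $G\subset\mathfrak S_K$ be generated by
$$
(1\;2\,\cdots\,k)\qquad\text{and}\qquad(k\;\,k{+}1\,\cdots\,K).
$$
By Lemma A.1, any two $k$-cycles are conjugate by an element of $G$. Consider the $K$-fold cover of $D$ with two branch points $a_1,a_2$ and these monodromies. It is connected and has Euler characteristic $K-2(k-1)=1$, so it is a disk. We write it as $q:D\to D$, with $q(z)=z^K$ near $\partial D$. For $k=2$ it is the irregular dihedral three-fold cover.

Put $E=D\times D$ and define
$$
P(z,w)=(q(z),w),\qquad Q(z,w)=(z,q(w)).
$$
The branching sets $\{a_1,a_2\}\times D$ and $D\times\{a_1,a_2\}$ meet in four points.

We call a $K$-fold branched cover $F:W\to E$ *admissible* if:

- $W$ is diffeomorphic to $E$;
- the branching set is a properly embedded oriented surface;
- every meridian has a $k$-cycle as its monodromy;
- the monodromy group contains a conjugate of $G$.

We give such covers their usual smooth structure, for which they are branched immersions. An admissible cover is injective on its ramification set.

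Suppose that an arc $\gamma$ meets an oriented surface only at its endpoints, and normally there. Thicken it to a solid cylinder $\gamma\times D^2$ which meets the surface in its two end disks. *Tubing along $\gamma$* replaces these disks by $\gamma\times S^1$. We only use tubes over which the orientation of the surface extends.

**Lemma 3.1.** *Let $F:W\to E$ be admissible, with branching set $B$. Fix two distinct interior points $b,b'\in B$ and short arcs leaving $B$ normally at these points. Let $S$ be an unknotted two-sphere in a small ball $\beta$ disjoint from $B$ and from the arcs.*

*There is a homotopy class $\omega$ of paths in $E-(B\cup S)$, joining the free ends of the short arcs, with the following property. Let $\gamma$ be an embedded arc made of the short arcs and a path in $\omega$. Let $B'$ be obtained from $B\cup S$ by tubing along $\gamma$. Then $B'$ is the branching set of an admissible cover $W\to E$ which agrees with $F$ near $\partial W$.*

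*Proof.* *Step 1: adding the sphere.* Let $\Delta\subset\beta$ be a three-ball bounded by $S$, and number the sheets over $\beta$. Choose a path $\gamma_0$ from $b$ to a point just on one side of $\Delta$, otherwise avoiding $B\cup\Delta$. Transporting the positive meridian at $b$ along $\gamma_0$ gives a $k$-cycle $x$, with support $A$.

Since $K>k$, there is a $k$-cycle $c$ whose support meets $A$ in exactly $k-1$ letters. Cut the sheets along $\Delta$ and reglue them by $c$. This gives a cover $W^+$ branched along $B\cup S$.

The cyclic $k$-fold cover of $\beta$ branched along $S$ is $S^4$ with $k$ open balls removed. Thus $W^+$ consists of this manifold and of $W$ with $k$ open balls removed, glued along $k$ three-spheres. In particular,
$$
W^+\cong W\,\#\,X,\qquad X=\#^{k-1}(S^1\times S^3).
$$
The group $\pi_1(W^+)$ is that of the dual graph of this decomposition. The graph has two vertices and one edge $\epsilon_i$ for each letter $i$ moved by $c$.

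*Step 2: choosing the arc.* Continue $\gamma_0$ by a short segment $\gamma_1$ which crosses $\Delta$ once, taking sheet $i$ to sheet $c(i)$. The transported meridian becomes $cxc^{-1}$.

Continue by a path $\gamma_2$ to $b'$, avoiding $B\cup\Delta$ before its endpoint. Changing $\gamma_2$ by loops conjugates the transported meridian by arbitrary elements of the monodromy group of $F$. By Lemma A.1, we can therefore arrange that it arrives at $b'$ as the monodromy of the positive meridian there. Let $\omega$ be the class of $\gamma_0\gamma_1\gamma_2$.

Now let $\gamma$ be any arc as in the statement. Its $k$ lifts beginning at the ramification point over $b$ all end at the ramification point over $b'$. They form a graph $\Theta\subset W^+$ with two vertices and with edges indexed by $A$.

In the dual graph, the edge of $\Theta$ with index $i$ gives the loop $\epsilon_i\epsilon_{c(i)}^{-1}$ if $c$ moves $i$. The one remaining edge gives the trivial loop. Since $c$ is a cycle, any $k-1$ of the $k$ loops $\epsilon_i\epsilon_{c(i)}^{-1}$ form a free basis. Therefore
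$$
\pi_1(\Theta)\xrightarrow{\ \cong\ }\pi_1(W^+). \tag{3.1}
$$

*Step 3: attaching the tube.* Let $U$ be a four-ball neighborhood of the solid cylinder around $\gamma$. It meets $B$ in two trivial disks, and it meets $B'$ in an unknotted annulus with the same oriented boundary.

The positive meridians of the two disks have the same monodromy. Hence the preimage of $U$ consists of trivial sheets and of the cyclic $k$-fold cover $Y_0$ branched along the disks. Replace $Y_0$ by the cyclic cover $Y_1$ of $U$ branched along the annulus. The two covers agree over $\partial U$, so we obtain a cover $W'\to E$ branched along $B'$. Its meridians map to $k$-cycles. Its monodromy group contains that of $F$, because loops can be moved off $U$ and $\beta$.

It remains to identify $W'$. Write $X=Y\cup Y'$ as the double of $Y=\natural^{k-1}(S^1\times D^3)$, and form the connected sum with $W$ inside $Y'$. The manifold $Y_0$ is a regular neighborhood of $\Theta$. By (3.1), it is also a regular neighborhood of a bouquet of circles representing a free basis of $\pi_1(W^+)$.

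Slides of one-handles realize the Nielsen transformations, so $Y$ is a regular neighborhood of a bouquet representing the same basis. Homotopic bouquets in a four-manifold are isotopic. Thus $Y_0$ is ambient isotopic to $Y$, and
$$
W'\cong W\,\#\,(Y'\cup Y_1)
$$
by a diffeomorphism which is the identity near the boundary.

By Laudenbach and Poénaru [14], every diffeomorphism of $\partial Y'$ extends over $Y'$. So $Y'\cup Y_1$ does not depend on the gluing map. One gluing is obtained by capping off the annulus with two trivial disks in a second four-ball. The result is the cyclic cover of $S^4$ branched along an unknotted sphere, which is $S^4$. Hence $W'\cong W$ relative to a neighborhood of the boundary. $\square$

The lemma restricts only the homotopy class of the arc in the complement of one branching set. This leaves enough freedom to treat $P$ and $Q$ together.

**Proposition 3.2.** *There are branched immersions $P',Q':E\to E$, agreeing with $P,Q$ near $\partial E$, such that:*

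1. *each has all indices equal to $k$ and is injective on its ramification set;*
2. *their branching sets are disjoint;*
3. *each ramification set has a normal framing which is constant, in the product coordinates of $E$, near each of its two boundary circles.*

*Proof.* Write $B_P$ and $B_Q$ for the branching sets. Give $\{a_2\}\times D$ the opposite of its complex orientation, and give the other three disks their complex orientations. Then $P$ and $Q$ are admissible, and each disk of $B_Q$ meets $B_P$ in two points of opposite sign.

We remove the two points $b,b'$ on the first disk of $B_Q$. Choose two further points $d,d'$ on this disk. Choose disjoint arcs in it, $\alpha$ from $b$ to $d$ and $\alpha'$ from $d'$ to $b'$, which meet $B_P$ only at $b$ and $b'$. Take unknotted spheres $S,S'$ in disjoint small balls away from both surfaces.

Apply Lemma 3.1 twice.

- For $P$, use the sphere $S$ and the points $b,b'$, with short arcs contained in $\alpha,\alpha'$. This gives a class $\omega$ in the complement of $\Sigma=B_P\cup S$.
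- For $Q$, use the sphere $S'$ and the points $d,d'$. This gives a class $\omega'$ in the complement of $\Sigma'=B_Q\cup S'$.

The homomorphism
$$
\pi_1\big(E-(\Sigma\cup\Sigma')\big)\longrightarrow\pi_1(E-\Sigma)\times\pi_1(E-\Sigma')
$$
is onto. Indeed, each factor is generated by based meridians. By general position, a based meridian of one surface can be chosen to bound a disk, with a tail, which misses the other surface.

We can therefore choose an embedded arc $\gamma'$ from $d$ to $d'$, with interior disjoint from $\Sigma\cup\Sigma'$, such that $\gamma'$ represents $\omega'$ and $\alpha\gamma'\alpha'$ represents $\omega$.

Tube $\Sigma'$ along $\gamma'$, using a solid cylinder thin enough to miss $\Sigma$. Call the result $B_Q^1$. It contains an arc $\gamma$ which follows $\alpha$, runs over the tube, and then follows $\alpha'$. This arc represents $\omega$.

Next, tube $\Sigma$ along $\gamma$, using the normal disk bundle of $B_Q^1$ over $\gamma$ as the solid cylinder. The orientation extends because $b$ and $b'$ have opposite signs. The resulting surface $B_P^1$ misses $B_Q^1$ near $\gamma$. Thus $b$ and $b'$ have been removed and no intersection has been created.

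By Lemma 3.1, the two new surfaces are the branching sets of admissible covers $E\to E$, unchanged near the boundary. The second disk of $B_Q$ is untouched and still carries two intersection points of opposite sign. Repeating the construction on that disk gives $P'$ and $Q'$, satisfying (1) and (2).

For (3), let $C$ be a component of either branching set. Near each of its boundary circles, choose a constant normal framing upstairs which is compatible with the orientation. This induces a constant normal framing downstairs.

The relative Euler number of the normal bundle of $C$ is the linking number of $\partial C$ with its framed push-off. These curves are parallel circles in a single face of $\partial E$, all of the form $\{\mathrm{pt}\}\times\partial D$ or all of the form $\partial D\times\{\mathrm{pt}\}$. So this number is zero. It is also zero if $C$ is closed. Since it equals $k$ times the relative Euler number upstairs, the framing upstairs extends. $\square$

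**Remark 3.3.** Lemma 3.1 uses a sheet outside the support of a meridian. Splitting a disk of index $2k-1$ into two disks of index $k$ supplies such sheets. Each application of Proposition 3.2 therefore lowers the index, and we will begin with an index large enough to allow all the applications needed.

## 4. Constructing smooth covers

We first construct a cover whose ramification set consists of spheres, each embedded by the covering map. The number of spheres will be independent of their index. We then remove the intersections among their images, one sphere at a time.

We use two standard results of immersion theory [5, 8].

- **(I1)** Let $X$ be a compact connected $n$-manifold with nonempty boundary. Every fiberwise isomorphism $TX\to TS^n$ is homotopic, through such maps, to the differential of an immersion.
- **(I2)** Two immersions $S^{n-1}\to S^n$ are regularly homotopic if their differentials are homotopic through fiberwise monomorphisms.

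We also use the disk theorem [17]: any two orientation-preserving embeddings of an $n$-ball in $S^n$ differ by a diffeomorphism of $S^n$.

Let $\Phi:X\to S^n$ be an orientation-preserving immersion of an $n$-manifold. Suppose it is injective on an embedded $(n-1)$-disk $\Delta\subset\operatorname{int}X$. Cut $X$ along $\Delta$, and cut $k-1$ copies of $S^n$ along $\Phi(\Delta)$. Each cut has an upper and a lower side. Order the $k$ pieces cyclically, and glue the lower side of each to the upper side of the next. We say that the resulting map $Z\to S^n$ is obtained by *adding sheets along $\Delta$*.

**Lemma 4.1.** *The map $Z\to S^n$ is a framed branched immersion, ramified with index $k$ along one sphere, which it embeds. There is a diffeomorphism $Z\cong X$ which is the identity outside a given neighborhood of $\Delta$.*

*Proof.* Let $U$ be a small ball neighborhood of $\Delta$ embedded by $\Phi$. The cyclic $k$-fold cover of $S^n$ branched along the unknot $\Phi(\partial\Delta)$ is the standard sphere, and this cover is framed. The ball $S^n-\operatorname{int}\Phi(U)$ has $k$ disjoint lifts to it. We obtain $Z$ by replacing one lift with $X-\operatorname{int}U$. By the disk theorem, the complement of that lift is a copy of $U$, attached by the identity. $\square$

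Put $V=S^{n-1}$. For immersions $\phi,\phi':V\to S^n$, write $\phi\prec\phi'$ if there is an integer $N\geq 1$ with the following property. For every $k\ge2$, there is a framed branched immersion $V\times[0,1]\to S^n$ such that:

- it restricts to $\phi$ on $V\times\{0\}$ and to $\phi'$ on $V\times\{1\}$;
- its ramification set consists of $N$ spheres in the interior, each of index $k$ and each embedded by the map.

The relation is transitive, since two such maps glue smoothly for a suitable choice of collars. It is unaffected by reparametrizing either immersion by a diffeomorphism of $V$ isotopic to the identity.

**Lemma 4.2.** *If $\phi$ and $\phi'$ are regularly homotopic, then $\phi\prec\phi'$.*

*Proof.* Extend an arbitrary immersion of $V$ to an orientation-preserving immersion $\Phi:V\times[-1,1]\to S^n$. Make this thickening thin enough that $V$ is covered by the interiors of closed disks $O_1,\dots,O_r$, with $\Phi$ embedding each $O_j\times[-1,1]$. For a smooth function $u:V\to(-1,1)$, put $\phi_u(x)=\Phi(x,u(x))$.

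*Step 1. If $u'>u$ outside the interior of one disk $O=O_j$, then $\phi_u\prec\phi_{u'}$.*

Choose $v:V\to(-1,1)$ with $v>u$ everywhere and $v<u'$ outside $\operatorname{int}O$. Add sheets to $\Phi$ along the graph $\Delta$ of $v|_O$, obtaining $Z\to S^n$. The graph of $u$ lies in the original piece of $Z$.

We lift $\phi_{u'}$ to $Z$ as follows. Where $u'\ge v$, use the graph of $u'$ in the original piece. Where $u'<v$, continue downward through the upper side of the cut into the adjacent copy of $S^n$. The second case occurs only over $\operatorname{int}O$. The lift is therefore a smooth embedding, disjoint from $\partial\Delta$ and from the graph of $u$.

Choose $u'':V\to(-1,1)$ with $u''>v$ everywhere. The same rule lifts $\phi_{(1-s)u'+su''}$ for all $s\in[0,1]$. This gives an isotopy from our lift to the graph of $u''$, avoiding $\partial\Delta$ and the graph of $u$.

By Lemma 4.1, the region of $Z$ between the graphs of $u$ and $u''$ is $V\times[0,1]$, with the given parametrizations of its ends. By isotopy extension, the same is true of the region between the graph of $u$ and the lift of $\phi_{u'}$. Restricting $Z\to S^n$ to this region proves the claim, with $N=1$.

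*Step 2. If $|u|,|u'|<\frac12$, then $\phi_u\prec\phi_{u'}$.*

Take a partition of unity $\{\lambda_j\}$ subordinate to $\{\operatorname{int}O_j\}$ and a small $\delta>0$. Put $u_0=u$ and
$$
u_j=u_{j-1}+\delta+\lambda_j\,(u'-u-r\delta).
$$
These functions take values in $(-1,1)$, and $u_r=u'$. Moreover, $u_j>u_{j-1}$ outside $\operatorname{int}O_j$. Now apply Step 1 and transitivity.

*Step 3.* Every immersion sufficiently $C^1$-close to $\Phi(\,\cdot\,,0)$ has the form $\phi_u\circ h$, with $u$ small and $h$ isotopic to the identity. So every immersion has a neighborhood in which any two members are related by $\prec$. Subdividing a regular homotopy proves the lemma. $\square$

**Proposition 4.3.** *Let $M$ be as in Theorem 1.4. There is an integer $N\ge1$ such that, for every $k\ge2$, there is a framed branched immersion $M\to S^n$ whose ramification set consists of $N$ spheres of index $k$, each embedded by the map.*

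*Proof.* Choose an isometric trivialization of $TM\oplus\mathbb R$. The unit vector of the summand $\mathbb R$ defines a map $M\to S^n$, covered by a fiberwise isomorphism $\Psi:TM\to TS^n$. Composing with a reflection if necessary, we may assume that $\Psi$ preserves orientation.

Write
$$
M=M_0\cup(V\times[0,1])\cup M_1,
$$
where $M_1$ is a ball and $V\times[0,1]$ is a collar around it. By (I1), there are immersions $f_i:M_i\to S^n$ whose differentials are homotopic to $\Psi|_{M_i}$.

The restriction of $\Psi$ to the collar gives a homotopy between the differentials of $f_0|_{V\times\{0\}}$ and $f_1|_{V\times\{1\}}$. By (I2), these two immersions are regularly homotopic. Lemma 4.2 supplies the required map on the collar. $\square$

We now insert the resolution of Section 3 along a submanifold of crossing points.

**Proposition 4.4.** *Let $k\ge2$, $K=2k-1$ and $N\ge2$. Suppose that $f:M\to S^n$ is a framed branched immersion of a closed manifold, with all indices equal to $K$. Suppose its ramification set is $R_1\sqcup\dots\sqcup R_N$, where each $R_i$ is a union of components and $f$ is injective on each $R_i$.*

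*Then there is a framed branched immersion $f':M\to S^n$, with all indices equal to $k$, whose ramification set is a union of $N-1$ such pieces.*

*Proof.* Choose disjoint tubular neighborhoods $T_i=R_i\times D$ on which
$$
f(x,z)=\phi_i(x,z^K).
$$
After shrinking them, we may assume that each $\phi_i:R_i\times D\to S^n$ is an embedding. Put $B_i=f(R_i)$.

We may replace $\phi_i$ by $\phi_i\circ h$, for any diffeomorphism $h$ of $R_i\times D$ supported in the interior. This changes $f$ only on $T_i$ and preserves the hypotheses. By Sard's theorem, a small change of this kind makes $B_2$ transverse to $B_1$. Let $L=B_1\cap B_2$, a closed $(n-4)$-manifold, possibly empty.

The normal bundle of $L$ is the sum of the restrictions of the two trivialized normal bundles. Choose a corresponding tubular neighborhood
$$
\psi:L\times D\times D\to S^n
$$
in which $B_1=\{z=0\}$ and $B_2=\{w=0\}$. Its $z$-disks extend to a framed tubular neighborhood of $B_1$, and its $w$-disks extend to one of $B_2$.

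By uniqueness of tubular neighborhoods, further changes of the above kind, followed by shrinking, arrange that the images of $\phi_1$ and $\phi_2$ meet exactly in the image of $\psi$, and that
$$
\psi(l,z,w)=\phi_1(\iota_1(l,w),z)=\phi_2(\iota_2(l,z),w)
$$
for embeddings $\iota_i:L\times D\to R_i$.

On every $T_i$, replace $\phi_i(x,z^K)$ by $\phi_i(x,q(z))$. Each $R_i$ is then replaced by two parallel copies of index $k$. Their union is framed, and it is embedded by the new map because $a_1\ne a_2$.

The parts of $T_1$ and $T_2$ lying over $\psi(L\times E)$ are two copies of $L\times E$. They are mapped by
$$
\psi\circ(\mathrm{id}_L\times P)\qquad\text{and}\qquad\psi\circ(\mathrm{id}_L\times Q).
$$
Replace $P,Q$ here by the maps $P',Q'$ of Proposition 3.2. Since these agree with $P,Q$ near $\partial E$, we obtain a branched immersion $f'$ defined on the same manifold $M$. All its indices equal $k$.

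The map $f'$ is framed. Indeed, the framings in Proposition 3.2(3) are constant near the boundary, so they extend as constant framings over the rest of each parallel copy of $R_1$ and $R_2$.

Finally, $f'$ is injective on the part of its ramification set contained in $T_1\cup T_2$. Over $\psi(L\times E)$ this follows from Proposition 3.2(1) and (2). Elsewhere it holds because the images of $\phi_1$ and $\phi_2$ are disjoint. This part is the first of the $N-1$ pieces, and the others lie in $T_3,\dots,T_N$. $\square$

*Proof of Theorem 1.4.* Let $N$ be the integer of Proposition 4.3. Since $N$ does not depend on the index, we may begin with a map of index
$$
2^{N-1}(k-1)+1.
$$
Proposition 4.4 lowers the number of pieces by one and changes an index $2m+1$ to $m+1$. After $N-1$ applications, the index is $k$ and the map is injective on its whole ramification set. The branching set is then an embedded submanifold. Its normal bundle is trivial, so it is orientable. $\square$

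*Proof of Corollary 1.5.* Lie groups are parallelizable. Homotopy spheres are stably parallelizable [11, Theorem 3.1]. Every closed hyperbolic manifold has a stably parallelizable finite cover [19]. Apply Theorem 1.4 with $k=2$. $\square$

*Proof of Theorem 1.6.* Statement (1) combines Theorem 1.3(3) with Theorem 1.4 for $k=3$.

For (2), necessity is Theorem 1.3(1). Conversely, a closed almost parallelizable manifold of signature zero is stably parallelizable, by the argument of [11, §3]. So Theorem 1.4 applies.

For (3), sufficiency is Theorem 1.4. If the branching set is orientable, then all rational Pontryagin classes of $M$ vanish by Theorem 1.3. The kernel of the Pontryagin character on $\widetilde{KO}(M)$ is the torsion subgroup. Hence $TM$ is stably trivial. $\square$

## Appendix A. Two cycles with a common letter

**Lemma A.1.** *Let $k\ge2$ and $K=2k-1$. Put $x=(1\;2\,\cdots\,k)$ and $y=(k\;\,k{+}1\,\cdots\,K)$. Then $xy$ is a $K$-cycle, and any two $k$-cycles in $\mathfrak S_K$ are conjugate by an element of $G=\langle x,y\rangle$.*

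*Proof.* The first assertion follows by multiplying the two cycles. If $k=2$, then $G=\mathfrak S_3$, so assume $k\ge3$.

The supports of $x$ and $y$ share only the letter $k$. Their commutator is therefore a three-cycle with support $\{a,k,b\}$, where $a<k<b$. Its conjugates by powers of $x$ all move $b$, and together they move $1,\dots,k$. Its conjugates by powers of $y$ all move $a$, and together they move $k,\dots,K$. These three-cycles generate a transitive group, and a transitive group generated by three-cycles is the alternating group. Hence $G$ contains every even permutation.

A $k$-cycle fixes $k-1\ge2$ letters, so it commutes with a transposition. A permutation conjugating it to another $k$-cycle can therefore be chosen to be even. $\square$
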